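\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand\E{\mathbb E}
\newcommand\PP{\mathbb P}
\newcommand\cE{\mathcal E}
\newcommand\cK{\mathcal K}
\newcommand\cP{\mathcal P}
\newcommand\cS{\mathcal S}
\newcommand\cT{\mathcal T}
\newcommand\fe{\mathfrak e}
\newcommand\fs{\mathfrak s}
\newcommand\eps{\varepsilon}
\newcommand\KL{D_{\mathrm{KL}}}
\newcommand\law{\operatorname{law}}

\begin{document}
\title{The ground state entropy of random MAX $2$-SAT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that at every clause density, including the whole unsatisfiable phase, a random $2$-CNF formula on $n$ variables has $\exp(\fs n+o(n))$ optimal assignments with high probability. The constant $\fs$ is the zero temperature limit of the entropy given by the M\'ezard--Parisi formula. Thus the zero temperature limit and the thermodynamic limit commute. They also commute, at every average degree, for the number of maximum independent sets and the number of maximum cuts of a sparse random graph, and for the number of ground states of the diluted $\pm J$ spin glass.
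\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background and motivation}
A random $2$-CNF formula in which a variable occurs $d$ times on average is typically satisfiable for $d<2$ and unsatisfiable for $d>2$~\cite{CR,Goerdt}. At every density it has \emph{optimal} assignments, which violate as few clauses as possible. The exponential growth rate of their number is the ground state entropy, the quantity that Monasson and Zecchina~\cite{MZ} set out to calculate. Achlioptas, Coja-Oghlan, Hahn-Klimroth, Lee, M\"uller, Penschuck and Zhou~\cite{ACH} determined it for $d<2$. For $d>2$ it was, to our knowledge, not known that the growth rate exists, or even that it is concentrated. The same goes for maximum independent sets and maximum cuts in sparse random graphs of general average degree.

The obstacle is an exchange of limits. The cavity method charges a factor $e^{-\beta}$ per violated clause, lets the number $n$ of variables tend to infinity, and only then sends $\beta\to\infty$. The first limit is now understood~\cite{OpenAI,Pan}. But the procedure cannot tell the optimum from an assignment that violates $o(n)$ more clauses, so it only gives an upper bound. If two families of assignments had the same energy up to $o(n)$ and different entropies, it would report the larger entropy. The optimum might lie in the smaller family, and one clause might decide the matter. In the satisfiable phase such effects can be controlled because the formula has room for more clauses and correlations decay. For $d>2$ there is no room to spare, and replica symmetry is expected to be broken.

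We prove that the limits commute at all densities, with no assumption on the pattern of replica symmetry breaking.

\subsection{The main result}
Fix $d>0$ and let $V=\{1,\ldots,n\}$. A \emph{literal} is a pair $(v,s)\in V\times\{\pm1\}$. Let $G$ be the signed multigraph with $\mathrm{Po}(dn/2)$ independent edges, each a pair of independent uniform literals. We treat four problems at once. An assignment $\sigma\in\{\pm1\}^V$ \emph{violates} the edge $((u,s),(v,s'))$ if
\[
\begin{array}{llll}
s\sigma_u=s'\sigma_v=-1&\text{(MAX $2$-SAT)},\qquad&s\sigma_u=s'\sigma_v&\text{($\pm J$ spin glass)},\\
\sigma_u=\sigma_v&\text{(MAX CUT)},&\sigma_u=\sigma_v=1&\text{(independent sets)}.
\end{array}
\]
In the first three problems the \emph{energy} $\cE(\sigma)=\cE_G(\sigma)$ is the number of violated edges. In the fourth it is twice that number plus $|\sigma^{-1}(-1)|$, so that the minimisers are the maximum independent sets. Let $Z_\infty(G)$ be the number of minimisers and put $Z_\beta(G)=\sum_\sigma e^{-\beta\cE(\sigma)}$. The limits
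\begin{equation}\label{eqlimits}
\phi(\beta)=\lim_{n\to\infty}\frac1n\E\log Z_\beta(G),\qquad \fe=\lim_{n\to\infty}\frac1n\E\min\cE
\end{equation}
exist by the interpolation method~\cite{BGT,FL}. The function $\phi(\beta)+\beta\fe$ is non-negative and non-increasing, so we can define
\begin{equation}\label{eqs}
\fs=\lim_{\beta\to\infty}\big(\phi(\beta)+\beta\fe\big)=\lim_{\beta\to\infty}\big(2\phi(\beta)-\phi(2\beta)\big).
\end{equation}

\begin{theorem}\label{Thm_main}
For each of the four problems and every $d>0$,
\[\lim_{n\to\infty}\frac1n\log Z_\infty(G)=\fs\qquad\text{in probability.}\]
\end{theorem}

For MAX $2$-SAT, $\phi(\beta)$ is the infimum of the M\'ezard--Parisi functional~\cite[Theorem~2.1]{Pan}, and that theorem covers the $\pm J$ spin glass as well. Hence $\fs$ is the constant term of the M\'ezard--Parisi formula as $\beta\to\infty$. Our proof does not use the formula. For MAX $2$-SAT with $d<2$ the constant is necessarily the one found in~\cite{ACH}.

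In fact we prove more. All low energy levels have the same growth rate, and an adversary who alters a few edges cannot change it.

\begin{theorem}\label{Thm_robust}
For every $\eps>0$ there is $\delta>0$ such that the following holds w.h.p. Let $\tilde G$ be obtained from $G$ by adding or deleting at most $\delta n$ edges, and let $\cE_{\tilde G}(\sigma)\le\min\cE_{\tilde G}+\delta n$. Then
\[\Big|\frac1n\log\big|\{\tau:\cE_{\tilde G}(\tau)=\cE_{\tilde G}(\sigma)\}\big|-\fs\Big|\le\eps .\]
\end{theorem}

Consequently Theorem~\ref{Thm_main} holds for every model that can be coupled with $G$ up to $o(n)$ edges. This includes the formula of~\cite{ACH}, formulas with exactly $\lfloor dn/2\rfloor$ clauses, and $G(n,d/n)$.

\subsection{Sectors}
The proof finds a satisfiable $2$-SAT formula inside the optimisation problem. For an assignment $\sigma$ and a vertex or edge $z$, let $K^L_z(\sigma)$ be the set of patterns on $z$ taken by those $\tau$ with $\cE(\tau)=\cE(\sigma)$ that differ from $\sigma$ only within distance $L$ of $z$. Any system $K$ of sets $K_v\subseteq\{\pm1\}$ and $K_{uw}\subseteq\{\pm1\}^2$ of permitted patterns is a $2$-SAT formula. We call $v$ \emph{free} if $|K_v|=2$ and \emph{frozen} otherwise. For adjacent free vertices we write $(u,a)\Rightarrow(w,b)$ if $(a,-b)\notin K_{uw}$. An \emph{implication path} is a chain of such implications through distinct vertices.

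Let $T$ be the $\mathrm{Po}(d)$ Galton--Watson tree with root $o$ and independent uniform signs on its half-edges. The \emph{empirical law} of a marked graph is its law when rooted at a uniform vertex. We write $H$ for Shannon entropy.

\begin{theorem}\label{Thm_sector}
There is a law $\mu$ of a $2$-SAT formula on $T$, almost surely without infinite implication paths, with the following property. Let $\sigma$ be any random assignment with $\E[\cE(\sigma)-\min\cE]=o(n)$. Then, as $n\to\infty$ and subsequently $L\to\infty$, the empirical law of $(G,K^L(\sigma))$ tends to $\mu$ in probability, and $n^{-1}H(K^L(\sigma)\mid G)\to0$.
\end{theorem}

Thus all near-optimal assignments have the same local structure of free and frozen variables, and all of their entropy comes from local moves that cost nothing.

\subsection{Preliminaries and notation}
Laws of rooted marked graphs carry the local weak topology. Limits of empirical laws obey the mass transport principle~\cite{AL}. In particular, on $T$ an invariant property that is unlikely at the root is unlikely to occur anywhere in a ball $B_r(o)$ of fixed radius. The \emph{boundary} of $B_r(v)$ consists of the vertices at distance $r$ from $v$.

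We write $I$ for mutual information and $\KL$ for relative entropy. If $Q$ is a product measure on $N$ coordinates, then $\KL(P\|Q)\ge\sum_i\KL(P_i\|Q_i)$. Moreover, by Marton's inequality~\cite{Marton}, $P$ and $Q$ have a coupling with expected Hamming distance at most $\sqrt{N\KL(P\|Q)/2}$.

For a symmetric $V\times V$ matrix $\kappa$ with non-negative entries, let $G(\kappa)$ contain independently $\mathrm{Po}(d\kappa(u,v)/(8n))$ copies of each ordered pair $((u,s),(v,s'))$. The \emph{uniform model} $G$ is $G(\mathbf 1)$, where $\mathbf 1$ is the all-ones matrix. We write $\succeq$ for the positive semidefinite order. The following is the standard interpolation bound~\cite{BGT,FL,GT}.

\begin{lemma}\label{Lem_int}
Let $\kappa'\succeq\kappa$ and $W:\{\pm1\}^V\to\mathbb R$. Then
\[\E\log\sum_\sigma e^{-\beta(W+\cE_{G(\kappa')})(\sigma)}\le\E\log\sum_\sigma e^{-\beta(W+\cE_{G(\kappa)})(\sigma)},\qquad
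\E\min(W+\cE_{G(\kappa')})\ge\E\min(W+\cE_{G(\kappa)}).\]
\end{lemma}
\begin{proof}
Move linearly from $\kappa$ to $\kappa'$. For literals $a,b$ let $P_{ab}$ be the Boltzmann probability of violating the edge $(a,b)$. The derivative of the expected logarithm is $\frac d{8n}\sum_{a,b}(\kappa'-\kappa)(a,b)\,\E\log(1-cP_{ab})$ with a constant $c\in(0,1)$. For each $\sigma$ the matrix of violation indicators is positive semidefinite. Hence so is $P$, and by Schur's theorem so is the matrix with entries $-\log(1-cP_{ab})=\sum_kc^kP_{ab}^k/k$. The derivative is therefore non-positive. The second inequality follows on letting $\beta\to\infty$.
\end{proof}

A disjoint union of uniform models of sizes $n_i$ has $\kappa=\bigoplus_i(n/n_i)\mathbf 1\succeq\mathbf 1$. Together with Fekete's lemma this gives \eqref{eqlimits}. If $G(\kappa)$ has at most $dn$ edges in expectation, then Azuma's inequality and Poisson tail bounds yield
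\begin{equation}\label{eqconc}
\PP\big[|\min\cE-\E\min\cE|>\alpha n\big]\le e^{-c(\alpha)n}
\end{equation}
for large $n$, where $c(\alpha)>0$ does not depend on $\kappa$. For fixed $\beta$ the same holds for $\log Z_\beta$.

A \emph{spatial model} is a graph $G(\kappa)$ whose vertices have \emph{positions} $x_v$ in a fixed finite set, subject to two conditions. First, $\kappa\succeq\mathbf 1$ and the row sums of $\kappa$ are $n+o(n)$. Second, the empirical law converges in probability to that of $T$ with positions given by a stationary reversible Markov chain. The uniform model and disjoint unions of spatial models are examples.

Another example is the \emph{ring}. Let $p(z)=\max\{1-|z|,0\}$ and fix integers $q\ge1$, $\Lambda\ge3$. Draw the $x_v$ independently and uniformly from $q^{-1}\mathbb Z/\Lambda\mathbb Z$ and put $\kappa(u,v)=\Lambda p(x_u-x_v)$. The Fourier coefficients of the probability vector $p/q$ lie in $[0,1]$. Thus $\mathbf 1\preceq\kappa\preceq\kappa'$, where $\kappa'(u,v)=q\Lambda$ if $x_u=x_v$ and $\kappa'(u,v)=0$ otherwise. Since $G(\kappa')$ is a disjoint union of uniform models of average degree $d+o(1)$, the ring has $\E\min\cE=\fe n+o(n)$.

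\section{Overview}

Let $(G,\sigma)$ be a sequence of random signed graphs with random assignments. Suppose that the empirical law of $G$ tends to that of $T$ in probability and that $G$ has $dn/2+o(n)$ edges in expectation. We call $\sigma$ \emph{near-optimal} if $\E[\cE(\sigma)-\min\cE]=o(n)$. We always pass to a subsequence along which the empirical law of $(G,\sigma)$ converges in distribution to a possibly random law $\omega$ of a pair $(T,\sigma)$. In the limit $\sigma$ is \emph{locally optimal}: no finite modification lowers its energy. Otherwise $G$ would admit $\Omega(n)$ improving moves that do not interact.

For a locally optimal $\sigma$ on a tree let $[\sigma]$ be the set of its finite modifications of equal energy. Let $K(\sigma)=\lim_LK^L(\sigma)$ list the patterns that occur in $[\sigma]$. Between adjacent free vertices draw an \emph{arc} $u\to w$ if $(-\sigma_u,\sigma_w)\notin K_{uw}$. Thus flipping $u$ forces flipping $w$.

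\begin{lemma}\label{Lem_tree}
Let $\sigma$ be locally optimal and $K=K(\sigma)$.
\begin{enumerate}
\item[(a)] Every assignment of a ball that satisfies $K$ extends to a member of $[\sigma]$. In particular, it minimises the energy of the ball given its boundary values.
\item[(b)] If no implication path of length $L$ starts at a vertex of $z$, then $K_z^L(\sigma)=K_z$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $\tau,\tau'\in[\sigma]$ agree at $u$, and exchange their restrictions to one branch at $u$. The total energy is unchanged and neither result is better than $\sigma$, so both belong to $[\sigma]$. Applying this edge by edge, outwards from the centre, proves (a). It follows that every finite modification of $\sigma$ that satisfies $K$ lies in $[\sigma]$. For (b), impose a pattern from $K_z$ and flip all vertices that can be reached from a flipped vertex along arcs leading away from $z$. The result satisfies $K$ and differs from $\sigma$ only within distance $L$ of $z$.
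\end{proof}

A \emph{sector} of a near-optimal $\sigma$ is a $2$-SAT formula $\cK$ on $G$ such that the empirical law of $(G,\sigma,\cK)$ converges to the law of $(T,\sigma,K(\sigma))$ under $\omega$. For instance, $K^L(\sigma)$ is a sector if $L=L(n)\to\infty$ slowly. Our aim is to show that the sector of an exact optimum has as many solutions as the sector of a low temperature sample. This takes four steps.

\subsection{Step 1: there are few sectors}
We call $G$ \emph{dispersed} if $H(G)\ge(d/2-o(1))\,n\log n$. This holds if each graph with $m$ edges has probability at most $e^{o(n\log n)}n^{-m}$, as it does in the uniform model.

\begin{proposition}\label{Prop_few}
If $G$ is dispersed and $\cK$ is a sector of a near-optimal assignment, then $H(\cK\mid G)=o(n)$.
\end{proposition}

\subsection{Step 2: all sectors look alike}
If two different local structures were optimal, we could put them side by side and interpolate to a uniform graph. There the choice between them could be made at many places independently, contrary to Step~1. This leads to the following.

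\begin{proposition}\label{Prop_local}
There is a law $\mu$ of $(T,K)$, almost surely without infinite implication paths, with the following property. Let $\cK$ be a sector of a near-optimal assignment of a spatial model. Then the empirical law of $(G,\cK,x)$ converges in probability. In the limit $(T,K)$ has law $\mu$, and given $(T,K)$ the positions form the Markov chain of the model.
\end{proposition}

\subsection{Step 3: repairing approximate solutions}
The next statement turns approximate counts into exact ones.

\begin{proposition}\label{Prop_repair}
For every $\eps>0$ there is $\eta>0$ with the following property. Let $\cK$ be a sector of a near-optimal assignment $\sigma$ of the uniform model. W.h.p., for all $\tilde G$ that differ from $G$ in at most $\eta n$ edges, every $\tau$ that violates at most $\eta n$ constraints of $\cK$ is within Hamming distance $\eps n$ of some $\tau'$ with $\cE_{\tilde G}(\tau')=\cE_{\tilde G}(\sigma)$.
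\end{proposition}
\begin{proof}
Call $v$ \emph{good} if $B_{j}(v)$ is a tree that meets no altered edge, $\sigma$ and $\tau$ satisfy $\cK$ on it, all of its assignments that satisfy $\cK$ are optimal given their boundary values, and no implication path of length $j$ starts at $v$. By Lemma~\ref{Lem_tree} and Proposition~\ref{Prop_local} we can choose $j$, and then $\eta$, so that w.h.p.\ for all $\tilde G$ and $\tau$ at most $\eps n$ vertices fail to be good.

Let $\Delta=\{v:\sigma_v\ne\tau_v\}$. For $u\in\Delta$ write $u\to w$ if $(\tau_u,\sigma_w)\notin\cK_{uw}$. For a good $v\in\Delta$, the set of vertices reachable from $v$ lies in $\Delta\cap B_{j-1}(v)$. List the good vertices of $\Delta$ as $v_1,v_2,\ldots$ and obtain $\sigma^i$ from $\sigma^0=\sigma$ by flipping everything reachable from $v_1,\ldots,v_i$.

Each $\sigma^i$ satisfies $\cK$ on the ball of each good vertex. Indeed, an edge with no flipped end carries the pattern of $\sigma$, and an edge with two carries that of $\tau$. An edge with one flipped end is satisfied because the flipped set is closed under $\to$. Now $\sigma^{i-1}$ and $\sigma^i$ differ only in $B_{j-1}(v_i)$, so they have the same energy. The last $\sigma^i$ agrees with $\tau$ at all good vertices.
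\end{proof}

\subsection{Step 4: all sectors have the same size}
For $b>0$ let
\[S_b(\cK)=\log\sum_{\tau\in\{\pm1\}^V}\exp\big(-b\cdot\#\{\text{constraints of $\cK$ that $\tau$ violates}\}\big).\]
We do not know that $\mu$ has a unique Gibbs measure, so Proposition~\ref{Prop_local} does not determine $S_b$. Instead we show that a sector, although it results from a global optimisation, behaves like a random formula with local law $\mu$.

\begin{proposition}\label{Prop_size}
Let $\cK,\cK'$ be sectors of near-optimal assignments of the uniform model. For every $b>0$ we have $n^{-1}(S_b(\cK)-\E S_b(\cK'))\to0$ in probability.
\end{proposition}

\begin{proof}[Proof of Theorems~\ref{Thm_main} and~\ref{Thm_robust}]
It suffices to prove Theorem~\ref{Thm_robust}. Every $\tau$ counted there has $\cE_G(\tau)\le\min\cE_G+5\delta n$. So the count is at most $Z_\beta(G)\exp(\beta\min\cE_G+5\beta\delta n)$, and the upper bound follows by choosing $\beta$ large and then $\delta$ small.

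Suppose that the lower bound fails. Then along a subsequence, for some $\delta=o(1)$, a counterexample $(\tilde G,\sigma)$ exists with probability bounded away from zero. When there is none, let $\sigma$ be optimal. Then $\sigma$ is near-optimal for $G$; let $\cK$ be a sector of it.

Draw $\sigma'$ with probability proportional to $e^{-\beta\cE_G}$, where $\beta\to\infty$ slowly. Its mean excess energy is at most $n\beta^{-1}\log2$, so $\sigma'$ is near-optimal. Moreover,
\[H(\sigma'\mid G)=\E\log Z_\beta+\beta\,\E\cE(\sigma')\ge\E\log Z_\beta+\beta\,\E\min\cE\ge\fs n-o(n).\]
Since $\sigma'$ satisfies its sector $\cK'=K^{L(n)}(\sigma')$, Proposition~\ref{Prop_few} gives $\E S_b(\cK')\ge H(\sigma'\mid G,\cK')\ge\fs n-o(n)$. By Proposition~\ref{Prop_size}, $S_b(\cK)\ge\fs n-o(n)$ w.h.p.

Choose $\eps'$ so that a Hamming ball of radius $\eps'n$ has at most $e^{\eps n/2}$ points. Let $\eta$ be supplied by Proposition~\ref{Prop_repair} for $\eps'$ and put $b=\eta^{-1}\log2$. The assignments that violate more than $\eta n$ constraints contribute at most $1$ to $e^{S_b(\cK)}$. Hence w.h.p.
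\[e^{\fs n-o(n)}\le e^{S_b(\cK)}\le1+e^{\eps n/2}\big|\{\tau:\cE_{\tilde G}(\tau)=\cE_{\tilde G}(\sigma)\}\big|,\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_sector}]
Consider any convergent subsequence. By Lemma~\ref{Lem_tree}(b) and Proposition~\ref{Prop_local}, $K^L(\sigma)$ differs from a sector in at most $(\eps_L+o(1))n$ places in expectation, where $\eps_L\to0$ depends on $\mu$ only. Now apply Propositions~\ref{Prop_few} and~\ref{Prop_local}.
\end{proof}

\section{Discussion}

Rigorous work on counting in random formulas has concentrated on the satisfiable phase. The result of~\cite{ACH} rests on Gibbs uniqueness, and it was extended to $k$-SAT in the uniqueness regime in~\cite{CCG}. He, Li and Yang~\cite{HLY} recently reached the condensation threshold for large $k$. Abbe and Montanari~\cite{AM} had earlier obtained the existence of the limit by interpolation for a range of satisfiable densities. For MAX $2$-SAT, MAX CUT and independent sets the \emph{value} of the optimum has been studied in depth, e.g.\ in~\cite{BGT,CGHS}. The M\'ezard--Parisi formula~\cite{MP} at positive temperature was proved by Panchenko~\cite{Pan} and by OpenAI~\cite{OpenAI}. These results imply the upper bound in Theorem~\ref{Thm_main}, and the lower bound is the contribution of this paper. A non-rigorous treatment of the number of minimum vertex covers appears in~\cite{ZZ}. Aizenman and Lieb~\cite{AiL} studied the same exchange of limits for lattice systems, where the degeneracy of the ground state can depend on the boundary condition.

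We borrow several tools. Step~1 uses the pinning technique of Montanari~\cite{Mont} and of Coja-Oghlan, Krzakala, Perkins and Zdeborov\'a~\cite{CKPZ}. The bound on implication paths in Step~2 is an insertion argument in the spirit of Burton and Keane~\cite{BK}. It takes over the role that subcriticality plays in~\cite{ACH}, and the repair in Step~3 is a form of the Unit Clause Propagation used there. The annealed exponent in Step~4 is a version of Bowen's $f$-invariant~\cite{Bowen} and of the entropy of Bordenave and Caputo~\cite{BC}; see also~\cite{BBS}. The ring is a spatially coupled model. Such models come from coding theory~\cite{KRU}, were introduced for constraint satisfaction by Hassani, Macris and Urbanke~\cite{HMU}, and were turned into a proof technique by Giurgiu, Macris and Urbanke~\cite{GMU}. Lemma~\ref{Lem_front} below resembles the potential function arguments of that literature. Bounding an entropy by revealing variables in a random order is also familiar~\cite{AP}.

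The proof gives no rate of convergence, and \eqref{eqs} is not a closed formula. Steps~1--3 use that the variables are Boolean and the constraints binary. With longer clauses the moves of zero cost are governed by a constraint system that could have frozen clusters of its own. The ground state entropy of MAX $k$-SAT for $k\ge3$ remains open.

\section{Proof of Proposition~\ref{Prop_few}}

\subsection{Outline}
We reveal a little of $\sigma$ and show that this determines the sector. Fix a small $\theta_0>0$ and draw $\theta\in[0,\theta_0]$ uniformly. For each vertex $v$ and each $k$ such that some ball around $v$ has exactly $k$ vertices, reveal $\sigma$ on that ball with probability $\theta4^{-k}$, independently. Let $\cP=\cP_\theta$ record $\theta$, the chosen pairs $(v,k)$ and the revealed values. At most $\theta_0n$ values are revealed in expectation, so
\begin{equation}\label{eqpin}
I(\cK;\cP\mid G)\le\theta_0n .
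\end{equation}
Let $\nu$ be the law of $\sigma$ given $(G,\cP)$, and mark each ball with its $\nu$-marginal. Along a subsequence the expected empirical law converges to the law of a triple $(T,\sigma,\nu)$. Here $\nu$ is a probability measure on the assignments of $T$, and $\sigma$ has law $\nu$ given $(T,\nu)$.

\begin{lemma}\label{Lem_LP}
Almost surely, for every ball $B=B_r(o)$, the marginal $\nu_B$ minimises the expected energy of $B$ among all laws that have the same one-vertex marginals on the boundary.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{Prop_few}]
All assignments in the support of $\nu$ are locally optimal. Define a formula $\Psi$ by $\Psi_z=\bigcup_{\tau\in\operatorname{supp}\nu}K_z(\tau)$. Then $K(\sigma)\subseteq\Psi$, and each $\Psi_{uw}$ projects onto $\Psi_u$ and $\Psi_w$.

We claim that every finite modification $\rho$ of $\sigma$ that satisfies $\Psi$ lies in $[\sigma]$. Only finitely many patterns of $\rho$ differ from those of $\sigma$. Each of them occurs in some $\tau'\in[\tau]$ with $\tau\in\operatorname{supp}\nu$. Take a ball $B$ whose interior contains all of these modifications, including that from $\sigma$ to $\rho$. In $\nu_B$, move a little mass from each $\tau_B$ to $\tau'_B$. Then pass to the tree-indexed Markov chain with the same vertex and edge marginals. Neither operation changes the expected energy or the one-vertex marginals on the boundary. So the chain is a minimiser in the sense of Lemma~\ref{Lem_LP}, and every assignment in its support is optimal given its boundary values. Both $\sigma_B$ and $\rho_B$ lie in the support, which proves the claim.

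Suppose that $-\sigma_v\in\Psi_v$. Let $D(v)$ be the set of vertices reachable from $v$ by steps from $u$ to $w$ with $(-\sigma_u,\sigma_w)\notin\Psi_{uw}$. Flipping $D(v)$ gives a solution of $\Psi$, and every solution that flips $v$ flips all of $D(v)$. By the claim, $v$ is free in $K(\sigma)$ if and only if $D(v)$ is finite. In the same way, $K_{uw}(\sigma)$ consists of those patterns of $\Psi_{uw}$ that agree with $\sigma$ at the frozen ends of $uw$.

Now also reveal each $\sigma_w$ independently with probability $\theta_0$. A vertex $w\neq v$ lies in $D(v)$ if and only if $\Psi$ has an implication path from $(w,\sigma_w)$ to a literal of $v$, and that literal is then $(v,\sigma_v)$. Hence almost surely $v$ is frozen if and only if $|\Psi_v|=1$ or infinitely many revealed values imply a value of $v$. In either case we learn $\sigma_v$.

So $K(\sigma)$ is a measurable function of $T$, $\nu$ and the revealed values. Up to an arbitrarily small error probability, the constraints at the root are therefore a function of a finite ball with rounded marginals. Evaluating this function at every vertex of $G$ predicts all but an arbitrarily small fraction of $\cK$. Fano's inequality and \eqref{eqpin} give $H(\cK\mid G)\le2\theta_0n+o(n)$, and $\theta_0$ was arbitrary.
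\end{proof}

\subsection{Hidden wirings}
Given $k$ disjoint sets of $N\le n$ vertices each, a \emph{wiring} is a partition of their union into $N$ tuples with one vertex from each set. There are $N!^{k-1}$ wirings. The next lemma says that correlations inside the tuples are invisible to an observer who does not know the wiring.

\begin{lemma}\label{Lem_wiring}
Let $\pi$ be a random wiring whose law has relative entropy $R$ with respect to the uniform one. Obtain $X$ by giving each tuple an independent sample from a law $P$ on $\{\pm1\}^k$. Let $Q$ be the product of the one-vertex marginals of $X$. Then $\KL(\law(X)\|Q)=O(R/\log n+k\sqrt n)$.
\end{lemma}
\begin{proof}
Let $M=\lfloor\frac12\log_2n\rfloor$ and draw $X^1,\ldots,X^M$ independently given $\pi$. Each vertex now carries a word in $\{\pm1\}^M$. Let $t_i$ be the empirical distribution of the words on the $i$-th set. Its law does not depend on $\pi$, and it takes at most $(n+1)^{\sqrt n}$ values.

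Under a uniform wiring, given the $t_i$, the words are arranged uniformly and independently on the $k$ sets. So in that case the density of $(X^1,\ldots,X^M)$ with respect to $Q^{\otimes M}$ is at most $\prod_i\PP[t_i]^{-1}$. By superadditivity and data processing,
\[M\,\KL(\law(X)\|Q)\le\KL(\law(X^1,\ldots,X^M)\|Q^{\otimes M})\le R+\sum_iH(t_i)\le R+k\sqrt n\log(n+1).\qedhere\]
\end{proof}

\subsection{Proof of Lemma~\ref{Lem_LP}}
Suppose that the lemma fails. Then there are a radius $r$, a signed tree $B$ with $k$ vertices, a number $D$ and two laws $P,P'$ on the assignments of $B$ with the following properties. The laws have equal one-vertex marginals on the boundary, and the expected energy under $P'$ is lower by some $\alpha>0$. Furthermore, for each $\eps>0$ there is $a>0$ such that in expectation at least $an$ balls of radius $r$ in $G$ are isomorphic to $B$, have degrees at most $D$ in $G$, and have a $\nu$-marginal within total variation distance $\eps$ of $P$. Call these balls \emph{eligible}.

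Select each $k$-vertex ball of radius $r$ with a small probability $\delta$. Keep those selected balls that are eligible and meet no other selected eligible ball. Their number $N$ satisfies $a\delta n/2\le\E N\le\delta n$.

\emph{The values on different balls are almost independent.} Let $g(\theta)$ be the expected sum of the entropies of the $\nu$-marginals of all $k$-vertex balls of radius $r$. This function is non-increasing with values in $[0,kn]$. Expose $\sigma$ on the selected balls in random order. The balls that precede a given one, together with $\cP_\theta$, can be coupled so as to reveal no more than $\cP_{\theta+4^k\delta}$. Hence, under $\nu$, the joint law of the selected balls has expected relative entropy at most
\[\delta\,\E[g(\theta)-g(\theta+4^k\delta)]\le k4^k\delta^2n/\theta_0\]
with respect to the product of their marginals. The same bound holds for the kept balls. By Marton's inequality, $\sigma$ can be coupled with independent samples from $P$ on the kept balls so that at most $\eps\E N+O(\delta^{3/2}n)$ balls disagree in expectation.

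\emph{The wiring is hidden.} Obtain $G'$ by deleting the edges of the kept balls. Let $\cS$ consist of $G'$, of $\cP$, and of the role in $B$ of each vertex of a kept ball. Given $\cS$, the graph $G$ is determined by a wiring $\pi$. Given $(\cS,\pi)$, the law of $\sigma$ is $\nu$.

Any random signed graph with $m'$ edges in expectation has entropy at most $m'\log n+O(n)$, as one sees by comparing it with independent geometric edge multiplicities of ratio $1/n$. Given $\theta$, the rest of $\cS$ has entropy $O(n)$. Since $G$ is dispersed,
\[H(\pi\mid\cS)\ge H(G)-H(G')-O(n)\ge(k-1)\,\E N\log n-o(n\log n).\]
So given $\cS$ the wiring has expected relative entropy $o(n\log n)$ with respect to the uniform one.

\emph{Improving the energy.} Let $X'$ consist of independent samples from $P'$ on the kept balls. Apply Lemma~\ref{Lem_wiring}, given $\cS$, to both $P$ and $P'$. On the boundary vertices the two product measures coincide. Combining Marton's inequality with the first coupling, we obtain an assignment $\sigma'$ such that $(\cS,\sigma')$ is distributed as $(\cS,\sigma)$, and such that $\sigma'$ and $X'$ disagree on at most $k\eps\E N+O(\delta^{3/2}n)+o(n)$ boundary vertices in expectation.

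Let $\tau$ equal $X'$ on the kept balls and $\sigma'$ elsewhere. The energy outside these balls is a function of $\cS$ and the assignment, so it has the same mean for $\sigma'$ as for $\sigma$. Therefore
\[\E\cE_G(\tau)\le\E\cE_G(\sigma)-(\alpha-C\eps)\E N+O(\delta^{3/2}n)+o(n),\]
with $C=C(k,D)$. For small $\eps$ and then small $\delta$ this contradicts near-optimality.\qed

\section{Proof of Proposition~\ref{Prop_local}}

\subsection{Outline}
The proposition reduces to a statement about a single model.

\begin{lemma}\label{Lem_single}
Let $\omega$ be the limit of the empirical law of $(G,\sigma,x)$ for a near-optimal assignment of a spatial model. Almost surely, under $\omega$ the formula $K(\sigma)$ has no infinite implication path, and given $(T,K(\sigma))$ the positions form the Markov chain of the model.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{Prop_local}]
Take two independent spatial models on $n$ vertices, each with a near-optimal assignment. Form their disjoint union and let the position of a vertex also record its part. By Lemma~\ref{Lem_single} the limiting laws of $(T,K)$ on the two parts agree almost surely. As they are independent, they are deterministic. To compare two different subsequences, take the union of a model on $n$ vertices from the first with $\lfloor n/n'\rfloor$ independent models on $n'$ vertices from the second, where $1\ll n'\ll n$, and argue in the same way.
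\end{proof}

\subsection{The tilted optimum}
A \emph{test} is a function $\gamma$ with values in $[-1,1]$ of a ball of some radius $r$ that is marked with constraints and positions. Fix a test, an integer $L$ and $\delta,t>0$, and let $R=r+L+2$. Declare each vertex a \emph{centre} independently with probability $\delta$. A vertex is \emph{outer} if its distance from every centre is at least $R$. Let $G_0$ consist of all vertices and of those edges that have an end which is not outer. For a centre $c$ let $\gamma_c(\sigma)$ be the value of $\gamma$ on $(B_r(c),K^L(\sigma),x)$. It depends on the graph only through $G_0$. Put
\[W(\sigma)=\cE(\sigma)-t\sum_{c}\gamma_c(\sigma).\]
Given the centres and $G_0$, the remaining edges form the original Poisson process restricted to the outer vertices.

We take $\delta$ so small that on $T$ all components of $G_0$ are finite. This is possible because the expected number of paths of length $(2R+1)k$ from $o$ that stay within distance $R$ of the set of centres is at most $d^{(2R+1)k}(C_R\delta)^k$.

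We define $W$ on the uniform model as well. For this purpose we generate positions by running the Markov chain of the given spatial model independently on each tree component of $G_0$. On the other components they are constant.

\begin{lemma}\label{Lem_transfer}
Let $\sigma$ be a near-optimal assignment of a spatial model with $\E\min\cE=\fe n+o(n)$. Suppose that, with probability bounded away from zero, the average of $\gamma(B_r(v),K^L(\sigma),x)$ over $v$ is at least $a$. On the uniform model let $\hat\sigma$ be a uniformly random minimiser of $W$, where $t\to0$ slowly. Then $\hat\sigma$ is near-optimal and $\E\sum_c\gamma_c(\hat\sigma)\ge a\delta n-o(n)$.
\end{lemma}

The uniform model, the ring and their disjoint unions all have $\E\min\cE=\fe n+o(n)$. They are the only spatial models that we use, and the term is to be read in this sense in Proposition~\ref{Prop_local} and Lemma~\ref{Lem_single}.

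\begin{proof}
First fix $t$. In the spatial model $\min W\le(\fe-ta\delta)n+o(n)$ with probability bounded away from zero. Changing an edge, or the status of a vertex as a centre, alters $\min W$ by at most a constant times the size of the surrounding $R$-balls. These sizes have bounded second moments, so $\min W$ has variance $O(n)$ by the Efron--Stein inequality. Hence $\E\min W\le(\fe-ta\delta)n+o(n)$.

Replace $\kappa$ by $\mathbf 1$ on the outer vertices. By Lemma~\ref{Lem_int} this does not increase $\E\min W$. In the spatial and in the uniform model the graph $G_0$, marked with centres and positions, has the same local limit, and this limit has finite components. So the two marked graphs can be coupled to be isomorphic up to $o(n)$ vertices and edges. It follows that the uniform model satisfies $\E\min W\le(\fe-ta\delta)n+o(n)$ too.

This gives $\E\cE(\hat\sigma)\le(\fe+2t)n+o(n)$. Since $\E\cE(\hat\sigma)\ge\fe n-o(n)$, it also gives the bound on $\E\sum_c\gamma_c(\hat\sigma)$. Now let $t\to0$ slowly.
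\end{proof}

\subsection{Implication paths are short}
\begin{lemma}\label{Lem_short}
There is a sequence $\eps_\ell\to0$, depending only on $d$, with the following property. Given $\ell$ and $R$, if $\delta$ is small enough, then in every limit of a near-optimal $\hat\sigma$ the probability that $K(\hat\sigma)$ has an implication path of length $\ell$ starting at $o$ is at most $\eps_\ell$.
\end{lemma}
\begin{proof}
Suppose that we add an edge between two outer vertices that $\hat\sigma$ does not violate. Then $\hat\sigma$ remains a minimiser and the set of minimisers can only shrink. So the probability of choosing $\hat\sigma$ does not decrease.

Let $\hat\omega$ be the limit of the empirical law of $(G,\hat\sigma)$ with its centres. A given signed edge between two given vertices has intensity $d/(4n)$, and one edge has a negligible effect on the empirical law. Therefore the Mecke formula for the Poisson process of outer edges shows that almost every $\hat\omega$ satisfies, for all $f\ge0$,
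\begin{equation}\label{eqinsert}
\E_{\hat\omega}\sum_{(u,w)}f(T,u,w)\ \ge\ \frac d4\,\E_{\hat\omega\otimes\hat\omega}\sum_{u\in T_1}\sum_e f(T_1+e+T_2,u,o_2).
\end{equation}
On the left $(u,w)$ ranges over the edges of $T$, directed away from the root. On the right $T_1,T_2$ are independent with roots $o_1,o_2$, the new tree is rooted at $o_1$, both $u$ and $o_2$ must be outer, and $e$ ranges over the signed edges between them that $\hat\sigma$ does not violate. The inequality is obtained first for indicators of finite neighbourhoods and extends to measurable $f$. From now on we fix such an $\hat\omega$.

For MAX $2$-SAT and the spin glass, call every free vertex both a \emph{head} and a \emph{tail}. For the other two problems call a free vertex a head if its value is $1$ and a tail if it is $-1$. In these two problems directed paths alternate between heads and tails. Indeed, an arc between equal values would put both $(1,1)$ and $(-1,-1)$ into $K_{uw}$. Exchanging the two witnesses across $uw$ would then lower their total energy.

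In all four problems a tail $u$ and a head $w$ in different trees can be joined by an unviolated edge that creates the arc $u\to w$. The finite moves of zero cost on the new tree are the pairs of old ones that leave this edge unviolated. As $u$ and $w$ are free, $K$ is unchanged on all old vertices and edges.

For odd $i$, let $N_i$ be the number of directed paths of length $i$ from $o$ to an outer tail if $o$ is an outer head, and let $N_i=0$ otherwise. We claim that
\begin{equation}\label{eqwidth}
\E N_i\le4/d .
\end{equation}
Let $F(M)$ be the probability that $o$ is an outer head at which a directed path of length $M$ starts. Components that consist of a single arc from an outer head to an outer tail have positive probability, so $F(M)>0$ by \eqref{eqinsert} and induction.

Take $T_1$ with no directed path of length $M$ from its root, and let $u$ be the end of a path counted by $N_i$. Take $T_2$ from the event that defines $F(M)$ and insert the arc $u\to o_2$. The new tree belongs to that event too. Moreover, $o_2$ is the only vertex at depth $i+1$ on a directed path of length $M+i+1$ from the root. So the inserted edge is determined by the new tree, and \eqref{eqinsert} yields
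\[F(M)\ge\frac d4\,\E[N_i;\ \text{no directed path of length $M$ starts at $o$}]\cdot F(M).\]
A free vertex can be flipped by a finite move, so only finitely many vertices are reachable from it. Cancelling $F(M)$ and letting $M\to\infty$ proves \eqref{eqwidth}.

Next let $k=2j+1$. Let $y$ be the probability that $N_k\ge1$ and that all of $B_k(o)$ is outer. Suppose that $y>0$ and put $M=8/(dy)$. By \eqref{eqwidth}, for any one odd $i$ this event retains probability at least $y/2$ if we also demand $N_i\le M$. Take $T_1$ from the event with $N_k\le M$, and let $u$ lie at an odd depth $i<k$ on a path counted by $N_k$. Take $T_2$ from the event with $N_{k-i-1}\le M$ and insert $u\to o_2$.

In the new tree the directed paths of length $k$ from the root span a subtree with at most $2M$ leaves. The inserted edge leaves a branch point of that subtree, and there are at most $4M$ such edges. There are $j$ choices of $i$, so \eqref{eqinsert} gives $4M\ge\frac d4\,j\,(y/2)^2$. That is,
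\[y^3\le512/(d^2j).\]
By mass transport, \eqref{eqwidth} also holds for paths that end at the root. Thus the same argument, with heads and tails interchanged, applies to those paths. Once $\delta$ is small, $B_k(o)$ is outer with probability close to one. Hence a long directed path is unlikely to start or to end at $o$, with a bound that depends only on its length and on $d$.

Finally, if one literal of an implication path agrees with $\hat\sigma$, then so do all later ones. So the path consists of a directed path, at most one further edge, and a reversed directed path. If its length is $\ell_1+\ell_2$, then either a directed path of length $\ell_1$ starts at $o$, or one of length $\ell_2$ ends in $B_{\ell_1}(o)$. Both events are unlikely for $1\ll\ell_1\ll\ell_2$.
\end{proof}

\subsection{Proof of Lemma~\ref{Lem_single}}
We use a countable family of tests, each with a target value $a_0$. The first kind is the indicator that an implication path of length $\ell$ starts at the root, with $a_0=\eps_\ell$. The second kind is the indicator of a given marked ball, minus the mean of this indicator when the positions are redrawn from the Markov chain. Here $a_0=0$, and we include the negatives of these tests. It suffices to show that almost surely $\E_\omega\gamma(B_r(o),K(\sigma),x)\le a_0$ for each test.

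Suppose that this mean exceeds $a_0+2\alpha$ with positive probability, where $\alpha>0$. For all large $L$ the hypothesis of Lemma~\ref{Lem_transfer} then holds with $a=a_0+\alpha$. So in a limit of $\hat\sigma$,
\begin{equation}\label{eqtilt}
\E[\gamma(B_r(o),K^L(\hat\sigma),x)\mid o\text{ is a centre}]\ge a_0+\alpha .
\end{equation}

In the uniform model the centres and positions can be generated from $G$ and independent random variables $U=(U_v)_{v\in V}$, one component of $G_0$ at a time. Let $\hat\cK$ be a sector of $\hat\sigma$. Proposition~\ref{Prop_few} gives $I(U;\hat\cK\mid G)=o(n)$. By Marton's inequality, $U$ can be changed at $o(n)$ vertices so as to become independent of $(G,\hat\cK)$. Hence in the limit the centres and positions are independent of $K(\hat\sigma)$ given $T$.

In particular, conditioning on $o$ being a centre does not affect the law of $(T,K(\hat\sigma))$. Given this event and $(T,K(\hat\sigma))$, the positions on $B_r(o)$ form the Markov chain. So for small $\delta$ the left side of \eqref{eqtilt} would be at most $a_0$ if we replaced $K^L$ by $K$; for the first kind of test this is Lemma~\ref{Lem_short}. By Lemmas~\ref{Lem_tree}(b) and~\ref{Lem_short}, the replacement changes the left side by less than $\alpha$ if we choose $L$ large and then $\delta$ small. This is a contradiction.\qed

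\section{Proof of Proposition~\ref{Prop_size}}

\subsection{Outline}
We show that the \emph{expected} number of formulas on $G$ with local law close to $\mu$ is subexponential. A union bound will then exclude all those for which $S_b$ is atypical.

To work with finite alphabets, fix a large integer $D$ and \emph{prune} as follows. Delete each edge independently with probability $1/D$. Then delete all edges at vertices whose remaining degree exceeds $D$. Finally, order the half-edges (\emph{ports}) of each vertex at random. The \emph{shape} $Y_v$ of a vertex is the list of the signs of its ports. Its \emph{label} $X_v$ consists of $Y_v$, $K_v$ and the constraints on the edges at its ports.

Pruning $\mu$ gives a labelled tree of mean degree $\bar d$. Cutting a typical edge splits it into an exchangeable pair of half-trees $A,B$, each of which records its cut port. Let $A_1,\ldots,A_k$ be the half-trees behind the ports of the root, where $k$ is the degree of the root. Define
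\[J=I(A;B),\qquad\Gamma=\KL\big(\law(X_o,A_1,\ldots,A_k)\,\big\|\,\law(X_o)\otimes\law(A)^{\otimes k}\big).\]
By the chain rule, convexity and mass transport,
\begin{equation}\label{eqGJ}
\Gamma\le\E\sum_{i=1}^k\KL\big(\law(A_i\mid X_o,(A_j)_{j\ne i})\,\big\|\,\law(A)\big)=\bar dJ .
\end{equation}
Lemma~\ref{Lem_slab} will show that $J<\infty$. Put
\[F=H(X_o\mid Y_o)-\Gamma+\frac{\bar d}2J .\]
Define $J_r,\Gamma_r,F_r$ by truncating all half-trees at depth $r$. Then $J_r\uparrow J$ and $\Gamma_r\uparrow\Gamma$, so $F_r\to F$.

The \emph{$r$-type} of a vertex consists of its label and the truncated half-trees behind its ports. In a finite graph these are read off the universal cover. Let $\cT_\xi$ be the set of labelled graphs on $V$ with ordered ports whose distribution of $r$-types is within $\xi$ of that of the pruned tree. The \emph{weight} of a member of $\cT_\xi$ is the probability that $G$, with randomly ordered ports, equals its underlying graph.

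\begin{lemma}\label{Lem_count}
As $n\to\infty$ and then $\xi\to0$, the total weight of $\cT_\xi$ is $\exp(n(F_r+\chi+o(1)))$, where $\chi=\chi(D)\to0$ as $D\to\infty$. The lower bound also holds for the ring, if the types include the positions and the tree carries an independent copy of the Markov chain.
\end{lemma}
\begin{proof}
We follow~\cite{BC}. The type of a vertex determines, for each of its ports, the pair $(a,a')$ of truncated half-trees on the two sides. The graphs that realise a given assignment of types are exactly the matchings that join ports of kind $(a,a')$ to ports of kind $(a',a)$. The conditions for such a matching to exist are rational and linear in the type counts, apart from parity. So they can be met with any desired accuracy.

Let $H_{\rm v}$ be the entropy of the $r$-type and $H_{\rm e}$ that of the truncated pair $(A,B)$, and put $m=\bar dn/2$. Up to factors $e^{o(n)}$ there are $e^{nH_{\rm v}}$ assignments of types, each with $\exp(m\log(2m)-m-mH_{\rm e})$ matchings. Each resulting graph has weight $e^{-dn/2}(d/(4n))^m/\prod_v\deg(v)!$. There are polynomially many type counts, and $H_{\rm v}-\frac{\bar d}2H_{\rm e}=H(X_o)-\Gamma_r+\frac{\bar d}2J_r$. This gives the formula with
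\[\chi=H(Y_o)-\E\log k!+\frac{\bar d}2\Big(\log\frac{d\bar d}4-1\Big)-\frac d2 .\]
As $D\to\infty$ we have $\bar d\to d$ and $H(Y_o)-\E\log k!\to d-d\log(d/2)$, so $\chi\to0$.

For the ring, let $h$ be the entropy of one step of the chain. The positions add $(1-\frac{\bar d}2)\log(q\Lambda)+\frac{\bar d}2h$ to $H_{\rm v}-\frac{\bar d}2H_{\rm e}$. They add $-\log(q\Lambda)+\frac{\bar d}2(\log(q\Lambda)-h)$ to the logarithmic weight per vertex. The two terms cancel.
\end{proof}

\begin{lemma}\label{Lem_zero}
We have $\limsup_{D\to\infty}F\le0$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{Prop_size}]
Fix $\alpha>0$. Given the types of all vertices, the matchings in the previous proof have equal weight, and a switching changes $S_b$ by at most $2b$. By Azuma's inequality, all but a fraction $e^{-cn}$ of them have $S_b$ within $\alpha n$ of its mean, where $c=c(\alpha,b,d)>0$.

Two assignments of types that occur in $\cT_\xi$ agree at all but $O(\xi n)$ vertices after a permutation. Their random matchings can be coupled to differ in $O(D\xi n)$ edges. So for small $\xi$ all the means are within $\alpha n$ of one number $a_n$. By Lemmas~\ref{Lem_count} and~\ref{Lem_zero} we can choose $D$ large, then $r$ large and then $\xi$ small so that the members of $\cT_\xi$ with $|S_b-a_n|>2\alpha n$ have total weight at most $e^{-cn/2}$.

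W.h.p.\ pruning deletes at most $\eps_Dn$ edges of $G$, where $\eps_D\to0$. The probability that $G$ consists of a given graph $g$ and at most $\eps_Dn$ further edges is at most
\[\PP[G=g]\cdot e^{dn/2}\,\PP[\mathrm{Po}(dn/2)\le\eps_Dn]\le\PP[G=g]\,e^{cn/4}\]
for large $D$. Hence w.h.p.\ no graph obtained from $G$ by deleting at most $\eps_Dn$ edges carries a labelling in $\cT_\xi$ with $|S_b-a_n|>2\alpha n$.

By Proposition~\ref{Prop_local}, the pruned versions of $\cK$ and $\cK'$ lie in $\cT_\xi$ w.h.p. Pruning changes $S_b$ by at most $b\eps_Dn\le\alpha n$. So $S_b(\cK)$ and $S_b(\cK')$ are within $3\alpha n$ of $a_n$ w.h.p. As $S_b/n$ is uniformly integrable, the assertion follows.
\end{proof}

It remains to prove Lemma~\ref{Lem_zero}. Proposition~\ref{Prop_few} bounds the typical number of sectors, whereas $F$ governs their expected number. We will see that on the ring the two cannot differ.

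\subsection{A slab has no distant influence}
Give the edges of the pruned tree independent height increments with density $p$, and let $\zeta$ denote one such increment. Fix a width $w>0$. Heights in a half-tree are measured from its root. Let $A(s)$ retain all shapes and increments of $A$, but only the labels of the vertices with height in $(s-w,s)$. Put $J(u,s)=I(A(u);B(s))$. This function is symmetric and at most $J$.

\begin{lemma}\label{Lem_slab}
We have $J<\infty$. For every $w$ we have $\inf_{s\le-1}\E J(s-\zeta,s)=0$.
\end{lemma}
\begin{proof}
Let $\cK$ be a sector of an optimal assignment of a ring with $\Lambda\gg w$. Condition on the positions and on the number $m$ of edges. Then the edges $e_1,\ldots,e_m$ are independent and identically distributed. Let $G'$ consist of the first $m'=\lceil(1-1/D)m\rceil$ of them. The \emph{slab} is the set of vertices with position in $(0,w)$. Let $\Xi$ record $\cK_v$ for all $v$ in the slab. For each $i$, let it also record which ends of $e_i$ lie in the slab and, if there is such an end, the constraint on $e_i$. By independence and the chain rule,
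\[\sum_{i>m'}I(e_i;\Xi,G')\le\sum_{i>m'}I(e_i;\Xi\mid e_1,\ldots,e_{i-1})\le H(\Xi)\le C_wn\,\frac{\log\Lambda}\Lambda .\]
Thus a random $i>m'$ has $I(e_i;\Xi,G')=O(\log\Lambda/\Lambda)$, where the constant depends on $d,D,w$ but not on $q$. The bound persists if we condition on the positions of the two ends of $e_i$.

Consider the $r$-balls in $G'$ around the two ends of $e_i$, with their positions and with the constraints at the vertices of the slab. If $e_i$ were independent of $(\Xi,G')$ given the positions of its ends, then these ends would be independent and uniform in their position classes. The two balls would then have a product law in the limit, since the empirical law converges to a deterministic limit by Proposition~\ref{Prop_local}. Their true limit law is that of the two sides of a typical edge under $\mu$, after thinning, with positions from the independent Markov chain. By data processing and lower semicontinuity of $\KL$, the two sides therefore have mutual information $O(\log\Lambda/\Lambda)$, on average over the positions of the ends.

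The edge survives the second stage of pruning if both ends have fewer than $D$ other edges. This is a product event of probability bounded away from zero, so conditioning on it costs only a constant factor. On this event each pruned side is a function of the corresponding thinned side.

If one end has position $x\in[w+1,\Lambda-1]$, then neither end lies in the slab. With $s=w-x$, the two sides determine the truncations of $B(s)$ and $A(s-\zeta)$. Letting $q\to\infty$ and then $r\to\infty$, we obtain
\[\frac1\Lambda\int_{w+1-\Lambda}^{-1}\E J(s-\zeta,s)\,ds=O\Big(\frac{\log\Lambda}\Lambda\Big).\]
The second claim follows as $\Lambda\to\infty$. For the first, repeat the argument on the uniform model with all of $V$ as the slab, so that $H(\Xi)=O(n)$. The constraint on $e_i$ itself takes boundedly many values and adds a bounded amount of information.
\end{proof}

\subsection{Moving the slab across the root}
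Let $h_w$ be the conditional entropy of $X_o$ given all shapes, all increments, and the labels of the vertices with height in $(-w,0)$.

\begin{lemma}\label{Lem_front}
We have $\limsup_{w\to\infty}h_w\le F$.
\end{lemma}
\begin{proof}
Let $\zeta_1,\ldots,\zeta_k$ be the heights of the children of the root. Define $\Gamma^1(s)$ like $\Gamma$, but given the $\zeta_i$ and with $A_i(s-\zeta_i)$ in place of $A_i$, both in the true law and in the reference law. Define $\Gamma^0(s)$ in the same way with $Y_o$ in place of $X_o$. Then
\begin{equation}\label{eqends}
\Gamma^1(0)-\Gamma^0(0)=H(X_o\mid Y_o)-h_w,\qquad
\liminf_{w\to\infty}\Gamma^1(w/2)\ge\Gamma,\qquad
\Gamma^0(s)\le\bar d\,\E J(s-\zeta,s)\quad(s<0).
\end{equation}
The first relation is the chain rule. The second holds because at $s=w/2$ all labels within distance less than $w/2$ of the root are retained. The third is proved like \eqref{eqGJ}.

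For a given shape of the root, its contribution to $\Gamma^0(s)$ or $\Gamma^1(s)$ has the form $\int g(u_1,\ldots,u_k)\prod_ip(s-u_i)\,du$. Here $g$ is the relative entropy with the half-trees $A_i(u_i)$, and it is bounded because $\Gamma<\infty$. Differentiate under the integral, and consider the term that contains $p'(s-u_i)$. By the chain rule, $g$ is the expected relative entropy of $A_i(u_i)$, given the root and the other half-trees, with respect to $\law(A(u_i))$, plus a term that does not depend on $u_i$. The latter term integrates to zero against $p'$.

The root and the other half-trees make up $B(s)$, provided that we use $\Gamma^0$ for $s<0$ and $\Gamma^1$ for $0<s<w$. Summing over $i$ and over the shapes, we find that in these ranges the derivative equals
\[\bar d\int J(u,s)\,p'(s-u)\,du .\]

Integrate over $s\in[s_0,w/2]$, where $s_0\le-1$. The part with $u\in[s_0,w/2]$ vanishes, since $J$ is symmetric and $p'$ is odd. The part with $u<s_0$ is non-positive. For $u>w/2$ the factor $p'(s-u)$ is the indicator of a triangle of area $1/2$. Hence
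\[\Gamma^1(w/2)-\Gamma^1(0)+\Gamma^0(0)-\Gamma^0(s_0)\le\bar dJ/2 .\]
By Lemma~\ref{Lem_slab} we can make $\Gamma^0(s_0)$ arbitrarily small, and the claim follows from \eqref{eqends}.
\end{proof}

\subsection{Proof of Lemma~\ref{Lem_zero}}
We first show how to recover an assignment from a formula $K$ with law $\mu$. Give the literals independent uniform weights in $(0,1)$. Each literal of a free vertex implies finitely many literals; let its \emph{load} be their total weight, including its own. Let $\sigma^*$ give each frozen vertex its permitted value and each free vertex the literal of smaller load. If $l\Rightarrow l'$, then $l'$ has at most the load of $l$, and $\neg l$ has at most the load of $\neg l'$. So $\sigma^*$ satisfies $K$.

By Lemma~\ref{Lem_tree}(a), on each ball $\sigma^*$ agrees with a member of the class that defines $K$. Hence $\sigma^*$ is locally optimal and $K(\sigma^*)\subseteq K$. Conversely, each pattern of $K$ can be reached from $\sigma^*$ by following finitely many implications. Thus $K(\sigma^*)=K$. Applied to a sector of the uniform model, local approximations of this rule give an assignment that violates $o(n)$ constraints. By Proposition~\ref{Prop_repair}, the mean energy of $\sigma^*$ per vertex is therefore $\fe$.

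Now suppose that $F\ge c>0$ for infinitely many $D$. For such a $D$ let $\eps=1/D$. Define the \emph{context} of a vertex to consist of the shapes and positions in its $r$-type, together with the labels at relative height in $(-w,0)$. Let $h$ be the entropy of $X_o$ given its context, under the Markov chain of the ring. By Lemma~\ref{Lem_front} we can choose $w$, then $r\ge D$, then $q$ and then $\Lambda$ so that
\[F_r\ge F-\eps,\qquad h+\frac{w+1}\Lambda\log(\text{number of labels})\le F+\eps .\]

Let $N$ be the number of labellings of the ring that lie in $\cT_\xi$, where $\xi<\eps$ is small. Lemma~\ref{Lem_count} gives $\E N\ge\exp(n(F+\chi-2\eps))$. On the other hand, for \emph{every} graph,
\begin{equation}\label{eqdet}
N\le\exp(n(F+2\eps)).
\end{equation}
To see this, generate a random labelling in increasing order of the positions, viewed in $[0,\Lambda)$. Vertices with position less than $w$ get uniform labels. For every other vertex the context is already known, and we draw its label from a strictly positive approximation of the law of $X_o$ given that context. If $\xi$ is small, each labelling in $\cT_\xi$ appears with probability at least $\exp(-n(F+2\eps))$. This proves \eqref{eqdet}.

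For large $D$ the two bounds imply that $\PP[N\ge e^{cn/2}]\ge\exp(n(\chi-5\eps))$. Let $D\to\infty$ slowly with $n$ and condition the ring on the event $N\ge e^{cn/2}$, which has probability $e^{-o(n)}$. Call the resulting graph $G^*$. It is dispersed. It has $o(n)$ vertices on cycles of any fixed length, because for bounded degrees linearly many such vertices have superexponentially small probability. Moreover, $\min\cE_{G^*}\ge\fe n-o(n)$ w.h.p. This follows from Lemma~\ref{Lem_int} and \eqref{eqconc}, applied given the positions, which are almost equidistributed whenever $N>0$.

Let $\cK^*$ be a uniformly random one of the $N$ labellings. The empirical law of $(G^*,\cK^*)$ tends to $\mu$. So local approximations of the rule for $\sigma^*$ produce an assignment of expected energy $\fe n+o(n)$. This assignment is near-optimal, and $\cK^*$ is a sector of it. But $H(\cK^*\mid G^*)\ge cn/2-o(n)$, which contradicts Proposition~\ref{Prop_few}.\qed

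\end{document}
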